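\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\E{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cC{{\mathcal C}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A description of all exponential bases for finite unions of intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a union of $n$ disjoint compact intervals with arbitrary endpoints. We characterize the sets $\Lambda\subseteq\R$ for which the exponentials with frequencies in $\Lambda$ form a Riesz basis for $L^2(S)$, and the separated sets for which they form a frame or a Riesz sequence. Each criterion is a Muckenhoupt condition on an $n\times n$ matrix function; for $n=1$ the first is Pavlov's theorem. Up to a bounded perturbation of mean zero, the frequency sets of the Riesz bases are exactly the separated sequences of density $|S|$ whose canonical product $\Phi$ satisfies $|\Phi(x+i)|^{2/n}\in A_2$. It follows that every exponential Riesz basis for $L^2(S)$ splits along every finite or countable partition of $S$ into intervals.
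\end{abstract}

\section{Introduction and main results}

For $\Lambda\subseteq\R$ let $\E(\Lambda)=\{e^{2\pi i\lambda(\cdot)}\}_{\lambda\in\Lambda}$, and call $\Lambda$ a \emph{Riesz spectrum} for a set $S$ if $\E(\Lambda)$ is a Riesz basis for $L^2(S)$. The Riesz spectra of an interval were described by Pavlov in 1979 \cite{Pav79}. Kozma and Nitzan \cite{KN15} proved that every finite union of intervals has a Riesz spectrum. In this paper we describe all of them. Throughout,
$$S=I_1\cup\dots\cup I_n,\qquad I_j=[a_j,b_j],\qquad a_1<b_1<a_2<\dots<a_n<b_n.$$

We begin with a consequence that needs no further notation. Pfander, Revay and Walnut \cite{PRW} proved it for $S=[0,1]$, $\Lambda=\Z$ and finite partitions.

\begin{theorem}\label{thm:split}
Let $\Lambda$ be any Riesz spectrum for $S$, and let $S$ be partitioned, up to a null set, into finitely or countably many intervals $T_k$ of positive length. Then $\Lambda$ can be partitioned into sets $\Lambda_k$ such that $\E(\Lambda_k)$ is a Riesz basis for $L^2(T_k)$ for every $k$.
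\end{theorem}

Theorem~\ref{thm:split} rests on our main result, for which we need some vocabulary. A set $\Lambda$ is \emph{separated} if the distances between its points are bounded below by a positive constant. It has \emph{density} $D(\Lambda)=a$ if $\#(\Lambda\cap[x,x+r])/r\to a$ as $r\to\infty$, uniformly in $x$. For a bounded set $I$, the space $PW(I)$ consists of the entire functions $\int_I f(t)e^{2\pi itz}\,dt$ with $f\in L^2(I)$. A \emph{weight} is a locally integrable function $W$ on $\R$ whose values are almost everywhere positive definite matrices. With $\langle\cdot\rangle_J$ denoting the average over an interval $J$, we write $W\in A_2$ if $W^{-1}$ is locally integrable and
\begin{equation}\label{eqn:A2}
\sup_J\ \big\|\langle W\rangle_J^{1/2}\,\langle W^{-1}\rangle_J^{1/2}\big\|<\infty .
\end{equation}
For scalar weights this is Muckenhoupt's condition.

\begin{definition}\label{def:gen}
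An entire $n\times n$ matrix function $G$ is an \emph{annihilating matrix} for $(S,\Lambda)$ if
\begin{itemize}
\item[\rm(i)] the entries in its $j$th row belong to $PW(I_j)+z\,PW(I_j)$, and
\item[\rm(ii)] the sum of the entries in each column vanishes on $\Lambda$.
\end{itemize}
It is a \emph{generating matrix} if, in addition, $\det G$ has simple zeros at the points of $\Lambda$ and no other zeros.
\end{definition}

\begin{theorem}\label{thm:main}
$\E(\Lambda)$ is a Riesz basis for $L^2(S)$ if and only if $\Lambda$ is separated, $D(\Lambda)=|S|$, and $(S,\Lambda)$ has a generating matrix $G$ with
$$G(x+i)^*\,G(x+i)\in A_2 .$$
In this case $G$ is unique up to right multiplication by an invertible constant matrix.
\end{theorem}

The determinant of $G$ is, up to an exponential factor, the canonical product
$$\Phi_\Lambda(z)=\lim_{r\to\infty}\prod_{\lambda\in\Lambda,\ |\lambda|<r}\Big(1-\frac z\lambda\Big),$$
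where the factor for $\lambda=0$ is $z$. The limit exists precisely when $\sum_{0<|\lambda|<r}1/\lambda$ converges, and we then put $w_\Lambda(x)=|\Phi_\Lambda(x+i)|^2$. Our next result determines exactly how much this explicit scalar function says about the basis property. Call two separated sets \emph{Avdonin equivalent} if they have increasing enumerations $\{\gamma_k\}_{k\in\Z}$ and $\{\lambda_k\}_{k\in\Z}$ with
$$\sup_{p\le q}\ \Big|\sum_{k=p}^q(\lambda_k-\gamma_k)\Big|<\infty .$$

\begin{theorem}\label{thm:scalar}
For a separated set $\Gamma\subseteq\R$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\Gamma$ is Avdonin equivalent to a Riesz spectrum for $S$.
\item[\rm(b)] $D(\Gamma)=|S|$, the product $\Phi_\Gamma$ exists, and $w_\Gamma^{1/n}\in A_2$.
\item[\rm(c)] $\Gamma$ is the disjoint union of sets $\Gamma_1,\dots,\Gamma_n$, where $\Gamma_j$ is a Riesz spectrum for $I_j$.
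\end{itemize}
\end{theorem}

So every basis for $S$ is a union of bases for its components. Conversely, every separated disjoint union of bases for the components becomes a basis for $S$ after a bounded perturbation of mean zero. Up to such perturbations, the Riesz spectra of $S$ depend only on its measure and its number of components.

Riesz sequences and frames have descriptions of the same kind. For separated $\Lambda$, let $\cC(\Lambda)$ be the space of meromorphic functions
$$c+\sum_{\lambda\in\Lambda}c_\lambda\Big(\frac1{z-\lambda}+\frac{\lambda}{1+\lambda^2}\Big),\qquad c\in\C,\quad\sum_{\lambda\in\Lambda}\frac{|c_\lambda|^2}{1+\lambda^2}<\infty .$$

\begin{definition}\label{def:polar}
A meromorphic $n\times n$ matrix function $K$ is a \emph{polar matrix} for $(S,\Lambda)$ if
\begin{itemize}
\item[\rm(i)] for each entry $k$ in its $j$th column, $e^{2\pi ia_jz}k$ and $e^{2\pi ib_jz}k$ belong to $\cC(\Lambda)$, and
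\item[\rm(ii)] entries in the same row have the same residue at each point of $\Lambda$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:onesided}
Let $\Lambda\subseteq\R$ be separated.
\begin{itemize}
\item[\rm(a)] $\E(\Lambda)$ is a Riesz sequence in $L^2(S)$ if and only if $(S,\Lambda)$ has an annihilating matrix $G$ with $G(x+i)^*G(x+i)\in A_2$.
\item[\rm(b)] $\E(\Lambda)$ is a frame for $L^2(S)$ if and only if $(S,\Lambda)$ has a polar matrix $K$ with $K(x+i)K(x+i)^*\in A_2$.
\end{itemize}
\end{theorem}

Within one interval, the pieces in Theorem~\ref{thm:split} can be chosen so that they recombine.

\begin{theorem}\label{thm:countable}
Let $\Lambda$ be a Riesz spectrum for an interval of length $a$, and let $\ell_1,\ell_2,\ldots>0$ be a finite or infinite sequence with sum $a$.
\begin{itemize}
\item[\rm(a)] There is a partition of $\Lambda$ into sets $\Lambda_k$ such that, for every nonempty index set $J$ that is finite or has finite complement,
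\begin{equation}\label{eqn:union}
\bigcup_{k\in J}\Lambda_k\ \text{ is a Riesz spectrum for the intervals of length }\ \sum_{k\in J}\ell_k .
\end{equation}
\item[\rm(b)] If the sequence is infinite, then for any disjoint sets $\Lambda_k\subseteq\Lambda$ the index sets $J$ satisfying \eqref{eqn:union} form a meagre subset of $\{0,1\}^\N$. In particular, \eqref{eqn:union} never holds for all nonempty $J$.
\end{itemize}
\end{theorem}

Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:tools} states the three results from the literature on which we mainly rely. Sections~\ref{sec:sum} and~\ref{sec:bands} contain the analytic part of the argument. There the components of $S$ become the coordinates of a vector valued Hardy space, and the matrices $G$ and $K$ are obtained from a pair of invariant subspaces. Sections~\ref{sec:thin} and~\ref{sec:fold} contain the combinatorial part. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:sampling} gives the resulting sampling formula and an example.

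\section{Related work}\label{sec:related}

For a single interval the theory is complete. Riesz bases are described in \cite{Pav79,HNP81}, where the problem is related to Toeplitz operators, and frames are described in \cite{OS02}. Avdonin \cite{A74} showed that perturbations which are small in the mean preserve the standard bases.

For several intervals, Landau \cite{Lan67} proved that every Riesz spectrum has density $|S|$. Bases were constructed in special cases, or with complex frequencies, in \cite{S95a,LSp96,LS97}, and in general in \cite{KN15}. Regarding a description of all bases, the closest work known to us is that of Belov and Mironov \cite{BM24}. They treat two intervals and give sufficient conditions that are close to being necessary. They also find that a basis for two intervals can differ by one point from a basis for an interval. We know of no earlier necessary and sufficient condition of Pavlov's type for arbitrary endpoints, even for $n=2$. Infinite unions of intervals \cite{KNO23,Lee26}, balls and triangles \cite{OC26,Wan26} can fail to have any Riesz spectrum, and we do not consider such sets.

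Our analytic method is not new. It is the projection method of \cite{Pav79,HNP81}. Avdonin and Ivanov \cite{AI95} developed it, together with generating matrix functions, for vector exponentials on a single interval, a setting to which unions of intervals of commensurable lengths can be reduced. The link between matrix Toeplitz operators and condition \eqref{eqn:A2} is due to Treil and Volberg \cite{TV97}. Here each coordinate is given its own interval, so that no arithmetic relation between the endpoints is needed.

Lyubarskii and Seip \cite{LS01} split an arbitrary Riesz spectrum of an interval into Riesz spectra for two complementary subintervals. Pfander, Revay and Walnut proved the following.

\begin{theorem}[\cite{PRW}]\label{thm:PRW}
Let $\ell_1,\ell_2,\ldots>0$ have sum $1$. If the sequence is finite, some partition of $\Z$ satisfies \eqref{eqn:union} for all nonempty $J$. If it is infinite and $M\in\N$ is given, some disjoint sets $\Lambda_k\subseteq\Z$ satisfy \eqref{eqn:union} whenever $1\le\#J\le M$.
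\end{theorem}

Theorem~\ref{thm:countable} replaces $\Z$ by any Riesz spectrum, removes the bound $M$, uses every frequency, and shows that arbitrary infinite $J$ cannot be admitted. The related problem of recombining the pieces into bases for disconnected subsets is studied in \cite{CL22,Lee24} and is not addressed here.

\begin{remark}{\rm
The perturbation in Theorem~\ref{thm:scalar}(a) cannot be omitted when $n\ge2$. For $S=[0,1]\cup[2,3]$, the set $\Gamma=\frac12\Z$ satisfies (b), but the functions in $\E(\Gamma)$ have period $2$ and are incomplete in $L^2(S)$. Thus the size of $\Phi_\Lambda$ alone does not decide the basis property.}
\end{remark}

\begin{remark}{\rm
Let $|S|=1$ and $\Gamma=\{k+\theta\operatorname{sgn}k\}_{k\in\Z}$ with $\theta\ge0$. Then $\Phi_\Gamma(z)=z\prod_{k\geq1}(1-z^2/(k+\theta)^2)$, and Stirling's formula gives $w_\Gamma(x)\asymp(1+|x|)^{-4\theta}$. By Theorem~\ref{thm:scalar}, $\Gamma$ is Avdonin equivalent to a Riesz spectrum for $S$ if and only if $\theta<n/4$. For $n=1$ this is the familiar threshold $1/4$. For $n\geq2$ it measures how far the bases for $S$ can depart from those for an interval, an effect first seen in \cite{BM24}.}
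\end{remark}

\section{Three tools}\label{sec:tools}

We use the standard theory of Hardy spaces freely; see \cite{Gar07}, and \cite{Pel03} for the vector valued case. We also use the elementary fact that a Riesz spectrum is separated.

\subsection{Matrix weights}

For an $n\times n$ weight $W$, let $L^2(W)$ be the space with norm $\|h\|_W^2=\int\langle Wh,h\rangle\,dx$. Let $P_+$ be the orthogonal projection of $L^2(\R,\C^n)$ onto the Hardy space of the upper half-plane.

\begin{theorem}[Treil and Volberg \cite{TV97}]\label{thm:TV}
There is a constant $C$ with $\|P_+h\|_W\le C\|h\|_W$ for all $h\in L^2\cap L^2(W)$ if and only if $W\in A_2$.
\end{theorem}

If $W\in A_2$, then $\langle W^{-1}\xi,\xi\rangle$ is a scalar $A_2$ weight for each $\xi\ne0$ \cite{TV97}. Consequently
\begin{equation}\label{eqn:poisson}
\int_\R\frac{\|W^{-1}(x)\|}{1+x^2}\,dx<\infty .
\end{equation}

\begin{lemma}\label{lem:A2}
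If $W\in A_2$, then $(\det W)^{1/n}\in A_2$. If $w_1,\dots,w_m$ are scalar $A_2$ weights, $\alpha_k\ge0$ and $\sum\alpha_k\le1$, then $\prod w_k^{\alpha_k}\in A_2$.
\end{lemma}

\begin{proof}
By Minkowski's inequality, $\det^{1/n}$ is concave on positive matrices. Hence
$$\langle(\det W)^{1/n}\rangle_J\,\langle(\det W)^{-1/n}\rangle_J\le\big(\det\langle W\rangle_J\,\det\langle W^{-1}\rangle_J\big)^{1/n}\le\big\|\langle W\rangle_J^{1/2}\langle W^{-1}\rangle_J^{1/2}\big\|^2 .$$
The second assertion follows from H\"older's inequality.
\end{proof}

\subsection{Canonical products and Pavlov's theorem}

We need the following facts from \cite[Lectures 16 and 17]{Lev96}. Let $f$ be entire of exponential type with $\int_\R\log^+|f|\,(1+x^2)^{-1}dx<\infty$. Suppose that its zeros are simple and form a set $\Lambda\subseteq\R$ of density $a$. By the Cartwright--Levinson theorem, $\Phi_\Lambda$ exists and
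\begin{equation}\label{eqn:cartwright}
f(z)=Ce^{2\pi i\kappa z}\Phi_\Lambda(z)\quad\text{with }\kappa\in\R,\qquad \lim_{y\to\pm\infty}\frac{\log|\Phi_\Lambda(iy)|}{|y|}=\pi a .
\end{equation}
Such an $f$ is outer in the upper half-plane exactly when its mean type $\lim_{y\to\infty}y^{-1}\log|f(iy)|$ is zero, and likewise in the lower half-plane. By Krein's theorem, an entire function that lies in the Smirnov class of both half-planes has exponential type zero.

\begin{theorem}[Pavlov \cite{Pav79,HNP81}]\label{thm:pavlov}
A set $\Lambda\subseteq\R$ is a Riesz spectrum for an interval of length $a$ if and only if it is separated, $D(\Lambda)=a$, the product $\Phi_\Lambda$ exists, and $w_\Lambda\in A_2$.
\end{theorem}

The usual statement asks that $\Phi_\Lambda$ have exponential type $\pi a$, in place of $D(\Lambda)=a$. The two forms agree by Landau's theorem, Lindel\"of's theorem and \eqref{eqn:cartwright}.

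\subsection{The folding lemma of Kozma and Nitzan}

Let $E\subseteq\T=\R/\Z$ be a finite union of arcs. For $M\in\N$ put
$$\mu_M(t)=\sum_{k=0}^{M-1}\chi_E\Big(\frac{t+k}{M}\Big),\qquad E_r=\{t\in\T:\mu_M(t)\ge r\},\quad r=1,\dots,M .$$

\begin{theorem}[{\cite[Lemma 2]{KN15}}]\label{thm:KN}
If $\Lambda_r\subseteq\Z$ is a Riesz spectrum for $E_r$ for each $r$, where $\Lambda_r=\emptyset$ if $|E_r|=0$, then $\bigcup_{r=1}^M(M\Lambda_r+r)$ is a Riesz spectrum for $E$.
\end{theorem}

\section{Adding two invariant subspaces}\label{sec:sum}

We work on the line $L=\{\im z=1\}$, which we identify with $\R$ when applying Theorem~\ref{thm:TV}. Let $\cL=L^2(L,\C^n)$. Let $H_+$ and $H_-$ be the Hardy spaces of the half-planes above and below $L$, scalar or $\C^n$-valued according to context. Thus $\cL=H_+\oplus H_-$.

Let $\cR$ be the span of the functions $\xi/(z-w)$ with $\xi\in\C^n$ and $w\notin L$. Such a function lies in $H_+$ if $w$ is below $L$, and in $H_-$ if $w$ is above $L$. If $W$ is a weight on $L$ with $\int_L\|W\|\,|z|^{-2}<\infty$, then $\cR$ is dense in $L^2(W)$. Indeed, if $g$ is orthogonal to $\cR$, the Cauchy integral of $Wg$ vanishes on both sides of $L$, so $Wg=0$.

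\begin{definition}
A function $g\colon L\to\C^n$ \emph{links} a pair $(X,N)$ of subspaces of $\cL$ if $g/(z-w)$ lies in $X$ for every $w$ below $L$, and in $N$ for every $w$ above $L$.
\end{definition}

The following is a one-sided form of the factorization theory of Toeplitz operators.

\begin{theorem}\label{thm:sum}
Let $X=U_1H_+$ and $N=U_2H_-$, where $U_1,U_2$ are measurable functions on $L$ whose values are unitary $n\times n$ matrices. Then $X+N=\cL$ if and only if there is an $n\times n$ matrix function $G$ on $L$ whose columns link $(X,N)$ and for which $G^*G\in A_2$.
\end{theorem}

\begin{proof}
Suppose that $G$ exists and put $W=G^*G$. The columns of $G/z$ lie in $\cL$, so $\cR$ is dense in $L^2(W)$. Multiplication by $G$ is an isometry of $L^2(W)$ onto $\cL$. Hence any $F\in\cL$ is the limit of a sequence $Gh_m$ with $h_m\in\cR$. We have $GP_+h_m\in X$ and $G(h_m-P_+h_m)\in N$, and both sequences converge by Theorem~\ref{thm:TV}. So $F\in X+N$.

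Conversely, let $X+N=\cL$ and put $U=U_2^*U_1$. Then $UH_++H_-=\cL$, so the Toeplitz operator $T_U=P_+U|_{H_+}$ is onto and its adjoint $T_{U^*}$ is bounded below. Since $U^*$ is unitary valued, the Hankel operator $(I-P_+)U^*|_{H_+}$ has norm less than $1$. By the matrix Nehari theorem \cite[Chapter 2]{Pel03}, there is a bounded analytic matrix function $\Psi$ above $L$ with $\|U^*-\Psi\|_\infty<1$. Put $V=U\Psi$. Then $\|I-V\|_\infty<1$, so $T_V$ is invertible and
\begin{equation}\label{eqn:angle}
\|Vf\|\le C\|T_Vf\|\le C\|Vf+h\|\qquad(f\in H_+,\ h\in H_-).
\end{equation}

Note that $1/z\in H_+$. Let $F_+$ be the matrix with columns $T_V^{-1}(e_k/z)$, where $e_1,\dots,e_n$ is the standard basis. Then $VF_+=I/z+F_-$, where the columns of $F_-$ lie in $H_-$. Define
$$G=z\,U_2VF_+=U_2(I+zF_-).$$
For $w$ below $L$, the first expression shows that $G\xi/(z-w)\in U_2VH_+=U_1\Psi H_+\subseteq X$. For $w$ above $L$, the second shows that $G\xi/(z-w)\in U_2H_-=N$. So the columns of $G$ link $(X,N)$.

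The function $\det(I+zF_-)$ is of bounded type below $L$ and equals $1$ at $z=0$. It is therefore nonzero almost everywhere on $L$, and $W=G^*G$ is a weight with $\int_L\|W\|\,|z|^{-2}<\infty$. By \eqref{eqn:angle} and the two inclusions just proved,
$$\|P_+h\|_W\le C\|h\|_W\qquad(h\in\cR).$$
Since $\cR$ is dense in $L^2(W+I)$, Fatou's lemma extends this inequality to $L^2\cap L^2(W)$. By Theorem~\ref{thm:TV}, $W\in A_2$.
\end{proof}

\section{Separating the bands}\label{sec:bands}

In this section $\Lambda$ is separated. A function in $PW(S)$ is the orthogonal sum of its components in the spaces $PW(I_j)$. We write these components as a column vector
$$F\in\cP:=PW(I_1)\times\dots\times PW(I_n),$$
so that the function itself is $\one^TF$, where $\one=(1,\dots,1)^T$. Restriction to $L$ identifies $\cP$, with an equivalent norm, with a closed subspace of $\cL$. The matrices
$$A(z)=\operatorname{diag}\big(e^{2\pi ia_j(z-i)}\big),\qquad B(z)=\operatorname{diag}\big(e^{2\pi ib_j(z-i)}\big)$$
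are unitary on $L$. Put $X=AH_+$ and $Y=BH_-$. These spaces consist of the functions whose $j$th component has spectrum in $[a_j,\infty)$ and in $(-\infty,b_j]$, respectively. Therefore
\begin{equation}\label{eqn:XY}
X\cap Y=\cP,\qquad X=\cP\oplus Y^\perp,\qquad X+Y=\cL .
\end{equation}

Functions in $Y$ are analytic below $L$, so we may define $RF=(\one^TF(\lambda))_{\lambda\in\Lambda}$ for $F\in Y$. A separated set on a line parallel to $L$ satisfies Carleson's interpolation condition. By the Shapiro--Shields theorem, $R\colon Y\to\ell^2(\Lambda)$ is bounded and onto. Let $N$ be its kernel.

The space $B^{-1}N\subseteq H_-$ is invariant under multiplication by bounded analytic scalar functions. It contains $\beta H_-$, where $\beta$ is the Blaschke product with zeros $\Lambda$. By the Beurling--Lax theorem, $N=U_2H_-$ for some unitary valued $U_2$, so Theorem~\ref{thm:sum} applies to $(X,N)$. It also applies to the annihilators
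$$X^\circ=\overline A H_+,\qquad N^\circ=\overline{U_2}H_-$$
with respect to the bilinear form $\int_Lk^TF\,dz$.

\begin{lemma}\label{lem:reduction}
$\E(\Lambda)$ is a Riesz sequence in $L^2(S)$ if and only if $X+N=\cL$. It is a frame for $L^2(S)$ if and only if $X^\circ+N^\circ=\cL$.
\end{lemma}

\begin{proof}
The system is a Riesz sequence if and only if $R$ maps $\cP$ onto $\ell^2(\Lambda)$, that is, $\cP+N=Y$. By \eqref{eqn:XY} this is equivalent to $X+N=\cL$.

The system is a frame if and only if $R$ is bounded below on $\cP$. Since $\|RF\|\asymp\dist(F,N)$ on $Y$, this means that $\|F\|\le C\dist(F,N)$ for $F\in\cP$. By \eqref{eqn:XY} and $N\subseteq Y$, it is equivalent to require such an inequality for $F\in X$. That says that $X\cap N=\{0\}$ and $X+N$ is closed, which by duality is equivalent to $X^\circ+N^\circ=\cL$.
\end{proof}

It remains to identify the linking functions.

\begin{lemma}\label{lem:columns}
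A function links $(X,N)$ if and only if it is the restriction to $L$ of some $g\in\cP+z\cP$ with $\one^Tg=0$ on $\Lambda$.
\end{lemma}

\begin{proof}
If $g\in\cP+z\cP$, then $g/(z-w)$ lies in $X$ for $w$ below $L$ and in $Y$ for $w$ above $L$. This proves sufficiency.

Let $g$ link $(X,N)$. Then $f=g/z\in X$ and $\nu=g/(z-2i)\in N$. Choose $\varphi\in\cP$ with $\varphi(2i)=2if(2i)$ and consider
$$\frac{g-\varphi}{z-2i}=\frac z{z-2i}\Big(f-\frac\varphi z\Big)=\nu-\frac\varphi{z-2i}.$$
The middle expression lies in $X$, because $f-\varphi/z\in X$ vanishes at $2i$. The last lies in $Y$. So this function lies in $\cP$, and $g\in\cP+z\cP$. Below $L$ we have $g=(z-2i)\nu$, whence $\one^Tg=0$ on $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:rows}
A function links $(X^\circ,N^\circ)$ if and only if it is the restriction to $L$ of a vector $k$ of meromorphic functions $k_1,\dots,k_n$ that have the same residues and satisfy $e^{2\pi itz}k_j\in\cC(\Lambda)$ for $t\in\{a_j,b_j\}$.
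\end{lemma}

\begin{proof}
For $d\in\ell^2(\Lambda)$ and $t\in\R$, put $q_{d,t}(z)=\sum_\lambda d_\lambda e^{2\pi it\lambda}/(z-\lambda)$. As $\Lambda$ is separated, the series converges in $H_+$. Since $R$ is onto, the functionals on $Y$ that vanish on $N$ are exactly $F\mapsto\sum d_\lambda\one^TF(\lambda)$ with $d\in\ell^2(\Lambda)$. By Cauchy's formula,
\begin{equation}\label{eqn:Ncirc}
h\in N^\circ\iff\text{there is }d\in\ell^2(\Lambda)\text{ with }e^{2\pi ib_jz}h_j-q_{d,b_j}\in H_-\text{ for all }j .
\end{equation}
Also, $h\in X^\circ$ if and only if $e^{2\pi ia_jz}h_j\in H_+$ for all $j$. Finally, if $q\in\cC(\Lambda)$ has residues $c_\lambda$ and $w\notin\R$, then
\begin{equation}\label{eqn:quot}
q(z)=q(w)+(z-w)\sum_{\lambda\in\Lambda}\frac{c_\lambda/(\lambda-w)}{z-\lambda}.
\end{equation}
Conversely, each function $c+(z-w)q_{d,t}$ with $c\in\C$ belongs to $\cC(\Lambda)$.

Let $k$ have the stated form, with common residues $c_\lambda$. Applying \eqref{eqn:quot} at the point $2i$ to $e^{2\pi ia_jz}k_j$ shows that $k/(z-w)\in X^\circ$ for $w$ below $L$. For $w$ above $L$, applying it at $w$ to $e^{2\pi ib_jz}k_j$ shows that $k/(z-w)$ satisfies \eqref{eqn:Ncirc} with $d_\lambda=c_\lambda/(\lambda-w)$.

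Now let $k$ link $(X^\circ,N^\circ)$. Take $d$ from \eqref{eqn:Ncirc} for $h=k/(z-2i)$. Fix $j$ and $t\in\{a_j,b_j\}$. The function $\phi(z)=e^{2\pi i(t-b_j)z}$ is bounded below $L$, and each $(\phi(z)-\phi(\lambda))/(z-\lambda)$ lies in $H_-$. Multiplying \eqref{eqn:Ncirc} by $\phi$ therefore gives
$$\frac{e^{2\pi itz}k_j}{z-2i}-q_{d,t}\in H_- .$$
On the other hand, $u=e^{2\pi itz}k_j/z\in H_+$, because $k/z\in X^\circ$ and $t\ge a_j$. The $H_-$-component of $zu/(z-2i)$ is $2iu(2i)/(z-2i)$. Hence
$$e^{2\pi itz}k_j=2iu(2i)+(z-2i)q_{d,t}\quad\text{on }L .$$
The right side belongs to $\cC(\Lambda)$. The resulting meromorphic extension of $k_j$ has residue $(\lambda-2i)d_\lambda$ at $\lambda$, and this does not depend on $j$.
\end{proof}

\section{Thinning a sequence}\label{sec:thin}

A \emph{counting function} $n_\Lambda$ of a separated set $\Lambda$ is an integer valued, right continuous step function that jumps by $1$ at each point of $\Lambda$ and nowhere else. It is determined up to an additive integer. We write $f\approx g$ if $f-g$ is bounded and has a bounded primitive. A relation of this kind that involves $n_\Lambda$ is meant for a suitable choice of the counting function.

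For separated sets $\Gamma$ and $\Lambda$, one of which has positive density,
\begin{equation}\label{eqn:avd}
\Gamma\text{ and }\Lambda\text{ are Avdonin equivalent}\iff n_\Gamma\approx n_\Lambda .
\end{equation}
The routine verification is in the appendix.

\begin{lemma}\label{lem:transfer}
Let $\Gamma$ and $\Lambda$ be separated, with $n_\Lambda(x)\approx\alpha n_\Gamma(x)+\beta x+c$ for some real $\alpha,\beta,c$. If $\Phi_\Gamma$ exists, then $\Phi_\Lambda$ exists and $w_\Lambda\asymp w_\Gamma^\alpha$.
\end{lemma}

\begin{proof}
Put $\rho(t)=\log(1+t^2)$ and $\rho_x(t)=\rho(t-x)-\rho(t)$. For fixed $x$ we have $\rho_x(t)=-2x/t+O(t^{-2})$ as $|t|\to\infty$. So $\Phi_\Lambda$ exists if and only if $\int_{-r}^r\rho_x\,dn_\Lambda$ converges for each $x$, and the limit is then $\log(w_\Lambda(x)/w_\Lambda(0))$. Also, $\int_{-r}^r\rho_x\,dt\to0$, because $\rho$ is even and $\rho'(t)\to0$.

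Let $\epsilon(t)=n_\Lambda(t)-\alpha n_\Gamma(t)-\beta t-c$, and let $\eta$ be a bounded primitive of $\epsilon$. Integrate by parts twice. The boundary terms tend to zero, and we obtain
$$\lim_{r\to\infty}\int_{-r}^r\rho_x\,d\epsilon=\int_\R\rho_x''\,\eta\,dt .$$
The modulus of the right side is at most $2\|\rho''\|_1\|\eta\|_\infty$, independently of $x$. Both assertions follow.
\end{proof}

We say that a measurable function $f\colon\R\to\R$ has \emph{slope} $b$ if
$$\sup_{x\in\R,\ 0\le s\le r}|f(x+s)-f(x)-bs|=o(r)\qquad(r\to\infty).$$
A separated set has density $a$ exactly when its counting function has slope $a$. The proof of the next lemma is the exchange argument of \cite[Section 5]{PRW}, with the error carried from block to block; compare also \cite{S95b,LS01}.

\begin{lemma}\label{lem:thin}
Let $\Gamma$ be separated with $D(\Gamma)=a$, and let $f$ have slope $b\in(0,a)$. Then there is a set $\Lambda\subseteq\Gamma$ with $n_\Lambda\approx f$.
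\end{lemma}

\begin{proof}
The gaps of $\Gamma$ are bounded by some $d<\infty$. For large $r$, consider the blocks $(kr,(k+1)r]$, $k\in\Z$. Put $p_k=\lfloor f(kr)\rfloor$ and $m_k=p_{k+1}-p_k$. Uniformly in $k$, we have $m_k=br+o(r)$, while the $k$th block contains $ar+o(r)$ points of $\Gamma$. For a set $Q$ of $m_k$ of these points define
$$\sigma_k(Q)=\int_{kr}^{(k+1)r}\Big(p_k+\#\big(Q\cap(kr,x]\big)-f(x)\Big)\,dx .$$
If $Q$ consists of the leftmost $m_k$ points, then
$$\sigma_k(Q)=\int_0^r\big(\min(as,br)-bs\big)\,ds+o(r^2)=\frac{b(a-b)}{2a}\,r^2+o(r^2).$$
The rightmost $m_k$ points give the same main term with the opposite sign. Fix $r$ so large that these two values are greater than $d$ and less than $-d$, respectively, for all $k$.

One can pass from the first choice to the second by repeatedly moving one chosen point to the next point of $\Gamma$, when that point is not chosen. Each move changes $\sigma_k$ by at most $d$. So every number in $[-d,d]$ is within $d$ of a value of $\sigma_k$. We may therefore choose $Q_0,Q_1,\dots$ successively so that all sums $\sum_{k=0}^m\sigma_k(Q_k)$ lie in $[-d,d]$. Choose $Q_{-1},Q_{-2},\dots$ in the same way.

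Let $\Lambda=\bigcup Q_k$, with the counting function for which $n_\Lambda(kr)=p_k$. Then $n_\Lambda-f$ is bounded. Its primitive is bounded on $r\Z$, and hence on $\R$.
\end{proof}

\section{Folding a union of intervals}\label{sec:fold}

To construct bases with a prescribed canonical product, we need $n$ independent degrees of freedom. We obtain them by iterating Theorem~\ref{thm:KN}, as in \cite{KN15}. An irrationality assumption, which can be arranged by a dilation, prevents endpoints from cancelling in the process. It also makes the choice of the folding parameter simple.

\begin{lemma}\label{lem:fold}
Let $E\subseteq\T$ be a union of $m\geq1$ disjoint closed arcs whose $2m$ endpoints have pairwise irrational differences. Then there are a periodic, possibly empty, set $P\subseteq\Z$, progressions $Z_k=M_k\Z+r_k\subseteq\Z$, and numbers $0<\beta_k<1/M_k$, $k=1,\dots,m$, such that
\begin{itemize}
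\item[\rm(a)] $P,Z_1,\dots,Z_m$ are pairwise disjoint and $D(P)+\sum\beta_k=|E|$, and
\item[\rm(b)] if each $\Lambda_k\subseteq Z_k$ is a Riesz spectrum for an interval of length $\beta_k$, then $P\cup\Lambda_1\cup\dots\cup\Lambda_m$ is a Riesz spectrum for $E$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=1$ take $P=\emptyset$, $Z_1=\Z$ and $\beta_1=|E|$.

Let $m\ge2$. Denote the endpoints by $t_1,\dots,t_{2m}$ and put $\tau(l)=\sum_p\pm e^{-2\pi ilt_p}$, with the sign $+$ at left endpoints and $-$ at right endpoints. For $l\ne0$, the $l$th Fourier coefficient of $\mu_M$ is $\tau(Ml)/(2\pi il)$. So the variance of $\mu_M$ on $\T$ is
$$v_M=\sum_{l\ne0}\frac{|\tau(Ml)|^2}{4\pi^2l^2}.$$
The differences $t_p-t_q$, $p\neq q$, are irrational, so for each $l\neq0$ the Ces\`aro means of $|\tau(Ml)|^2$ over $M$ tend to $2m$. By dominated convergence, the means of $v_M$ tend to $m/6\ge1/3$. Fix $M$ with $v_M>1/4$. Then the essential range of $\mu_M$ is not contained in a set of two consecutive integers. Hence at least two of the level sets $E_r$ satisfy $0<|E_r|<1$. Call such level sets proper.

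The function $\mu_M$ jumps by $\pm1$ at the $2m$ distinct points $Mt_p$, and each of them is an endpoint of exactly one level set. So the proper level sets have $m$ arcs in total, each has fewer than $m$ arcs, and their endpoints again have irrational differences. Apply the induction hypothesis to each proper level set, and use the spectrum $\Z$ for each level set of full measure. Map the resulting sets for $E_r$ by $\lambda\mapsto M\lambda+r$, and divide the corresponding lengths by $M$. Now (b) follows from Theorem~\ref{thm:KN}. Part (a) holds because different levels use different residues modulo $M$, and $\sum_r|E_r|=M|E|$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Part (a) is the combination of Lemma~\ref{lem:reduction}, Theorem~\ref{thm:sum} and Lemma~\ref{lem:columns}. For (b), apply Theorem~\ref{thm:sum} to $(X^\circ,N^\circ)$. By Lemma~\ref{lem:rows}, the matrices whose columns link this pair are the transposes of the polar matrices $K$. The weight $(K^T)^*K^T$ is the complex conjugate of $KK^*$, and conjugation preserves \eqref{eqn:A2}. Lemma~\ref{lem:reduction} completes the proof.
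\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use repeatedly that if $g\in\cP+z\cP$ and $g(w)=0$, then $g/(z-w)\in\cP$.

\emph{Necessity.} Let $\Lambda$ be a Riesz spectrum for $S$. It is separated, it has density $|S|$ by \cite{Lan67}, and $R$ is injective on $\cP$. Let $G$ be given by Theorem~\ref{thm:onesided}(a). Since $\det G\not\equiv0$, we have $G\xi\not\equiv0$ for each $\xi\ne0$.

Suppose that $G(w)\xi=0$ with $w\notin\Lambda$. Then $G\xi/(z-w)$ lies in $\cP$ and in the kernel of $R$, so $\xi=0$. Thus $G$ is invertible off $\Lambda$.

Let $\lambda\in\Lambda$. Then $\one^TG(\lambda)=0$, so $G(\lambda)$ is singular. If $G(\lambda)\xi=0$, then $G\xi/(z-\lambda)\in\cP$, and its only possibly nonzero sample is $\one^TG'(\lambda)\xi$. The functional $\xi\mapsto\one^TG'(\lambda)\xi$ is therefore injective on $\ker G(\lambda)$. So this kernel is spanned by one vector $\xi_\lambda$, normalized by
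\begin{equation}\label{eqn:xi}
G(\lambda)\xi_\lambda=0,\qquad \one^TG'(\lambda)\xi_\lambda=1 .
\end{equation}
It follows that $\adj G(\lambda)=c\,\xi_\lambda\one^T$ with $c\ne0$. Hence $(\det G)'(\lambda)=\operatorname{tr}(\adj G(\lambda)\,G'(\lambda))=c\ne0$, and $G$ is a generating matrix.

For uniqueness, let $g$ be a column of any annihilating matrix and put $\xi=G(i)^{-1}g(i)$. Then $(g-G\xi)/(z-i)$ lies in $\cP$ and in the kernel of $R$, so $g=G\xi$.

\emph{Sufficiency.} By Theorem~\ref{thm:onesided}(a), $\E(\Lambda)$ is a Riesz sequence. To prove completeness, let $F\in\cP$ with $RF=0$ and put
$$h=G^{-1}F=\frac{(\adj G)F}{\det G}.$$
At $\lambda\in\Lambda$ the zero of $\det G$ is simple, so $G(\lambda)$ has rank $n-1$. Every row of $\adj G(\lambda)$ is then a multiple of $\one^T$, and the numerator vanishes at $\lambda$. Thus $h$ is entire.

The entries of $A^{-1}G$ and $A^{-1}F$ are $O(1+|z|)$ in the closed upper half-plane, and those of $B^{-1}G$ and $B^{-1}F$ are $O(1+|z|)$ in the closed lower half-plane. In particular, \eqref{eqn:cartwright} applies to $\det G$ with $a=|S|$. The mean types of $\det(A^{-1}G)$ in the upper half-plane and of $\det(B^{-1}G)$ in the lower half-plane are
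$$2\pi\sum_ja_j-2\pi\kappa+\pi|S|\qquad\text{and}\qquad-2\pi\sum_jb_j+2\pi\kappa+\pi|S| .$$
Both are nonpositive and their sum is zero. So both vanish, and the two determinants are outer in their respective half-planes. By Cramer's rule,
$$h=(A^{-1}G)^{-1}A^{-1}F=(B^{-1}G)^{-1}B^{-1}F$$
lies in the Smirnov class of both half-planes. Therefore $h$ has exponential type zero.

With $W=G^*G$ on $L$, we have $\|h\|_W=\|F\|_{\cL}<\infty$. By \eqref{eqn:poisson} and the Cauchy--Schwarz inequality, $h/z$ is integrable on $L$. So $h/z$ lies in the Hardy space $H^1$ above $L$, and $h(z)=O(|z|)$ on the line $\im z=2$. By the Phragm\'en--Lindel\"of principle, $h$ is a polynomial. The integrability of $h/z$ on $L$ forces $h=0$, so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
(a)$\Rightarrow$(b). Let $\Lambda$ be a Riesz spectrum for $S$ that is Avdonin equivalent to $\Gamma$, and let $G$ be its generating matrix. By \eqref{eqn:cartwright}, $w_\Lambda(x)$ is a constant multiple of $\det(G^*G)(x+i)$. Theorem~\ref{thm:main} and Lemma~\ref{lem:A2} give (b) for $\Lambda$. By \eqref{eqn:avd} and Lemma~\ref{lem:transfer}, (b) holds for $\Gamma$ as well.

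(c)$\Rightarrow$(b). Densities add, and $w_\Gamma=\prod_jw_{\Gamma_j}$. Apply Theorem~\ref{thm:pavlov} and Lemma~\ref{lem:A2}.

For the remaining implications assume (b), and put $\delta(x)=n_\Gamma(x)-|S|x$. This function has slope $0$. Lemma~\ref{lem:transfer} and Theorem~\ref{thm:pavlov} show that, for separated $\Lambda'$, $\beta>0$ and $c\in\R$,
\begin{equation}\label{eqn:share}
n_{\Lambda'}(x)\approx\beta x+\frac{\delta(x)-c}n\quad\Longrightarrow\quad\Lambda'\text{ is a Riesz spectrum for the intervals of length }\beta .
\end{equation}

(b)$\Rightarrow$(c). For $j=1,\dots,n-1$ in turn, use Lemma~\ref{lem:thin} to choose $\Gamma_j\subseteq\Gamma\setminus\bigcup_{l<j}\Gamma_l$ with $n_{\Gamma_j}(x)\approx|I_j|x+\delta(x)/n$. The lemma applies because the set from which we choose has density $\sum_{l\ge j}|I_l|>|I_j|$. By subtraction, the remaining set $\Gamma_n$ satisfies the same relation with $j=n$. Now use \eqref{eqn:share}.

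(b)$\Rightarrow$(a). Conditions (a) and (c), and hence also (b), are unchanged if $S$ is translated or if $(S,\Gamma)$ is replaced by $(sS,\Gamma/s)$ with $s>0$. We may therefore assume that $S\subseteq(0,1)$ and that its endpoints have pairwise irrational differences. Apply Lemma~\ref{lem:fold} with $E=S$ and $m=n$. Since $P$ is periodic, $n_P(x)\approx D(P)x+c$ for some $c\in\R$. By Lemma~\ref{lem:thin}, there are sets $\Lambda_k\subseteq Z_k$ with
$$n_{\Lambda_k}(x)\approx\beta_kx+\frac{\delta(x)-c}{n},\qquad k=1,\dots,n .$$
By \eqref{eqn:share} and Lemma~\ref{lem:fold}(b), $\Lambda=P\cup\bigcup_k\Lambda_k$ is a Riesz spectrum for $S$. Adding the counting functions gives $n_\Lambda(x)\approx|S|x+\delta(x)=n_\Gamma(x)$. So $\Lambda$ is Avdonin equivalent to $\Gamma$, by \eqref{eqn:avd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
Write $\Lambda_J=\bigcup_{k\in J}\Lambda_k$ and $\ell_J=\sum_{k\in J}\ell_k$.

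(a) Enumerate $\Lambda$ in any order as $\lambda_1,\lambda_2,\dots$. We choose the sets $\Lambda_k$ successively so that $n_{\Lambda_k}\approx(\ell_k/a)\,n_\Lambda$. Before the $k$th step, the unused points have a counting function $\approx a^{-1}\big(\sum_{l\ge k}\ell_l\big)n_\Lambda$. If $k$ is the last index, let $\Lambda_k$ consist of all of them. Otherwise choose $\Lambda_k$ among them by Lemma~\ref{lem:thin}. If $\lambda_k$ is still unused after this, exchange it for any one point of $\Lambda_k$. The exchange alters $n_{\Lambda_k}$ only on a bounded interval, and it ensures that the sets $\Lambda_k$ exhaust $\Lambda$.

If $J$ or its complement is finite, then $n_{\Lambda_J}\approx(\ell_J/a)\,n_\Lambda$. By Lemmas~\ref{lem:transfer} and~\ref{lem:A2}, $w_{\Lambda_J}\asymp w_\Lambda^{\ell_J/a}\in A_2$, and Theorem~\ref{thm:pavlov} gives \eqref{eqn:union}.

(b) Put $\delta_J(x)=n_{\Lambda_J}(x)-\ell_Jx$, normalized by $\delta_J(0)=0$. Let $\|\cdot\|_*$ be the BMO seminorm defined by mean square oscillation. Property \eqref{eqn:union} implies that $\|\delta_J\|_*<\infty$; see \cite{HNP81}. Each bounded interval meets only finitely many $\Lambda_k$, so $J\mapsto\delta_J$ is continuous from $\{0,1\}^\N$ to $L^2_{\rm loc}$. Hence the sets $\{J:\|\delta_J\|_*\le C\}$, $C\in\N$, are closed, and it suffices to show that they have empty interior.

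Suppose that one of them does not. Subtracting a fixed $\delta_{J_0}$, we find $p$ such that $\|\delta_J\|_*\le2C$ for all finite $J\subseteq\{p+1,p+2,\dots\}$. Then every signed sum $\sum_{k=p+1}^{p+m}\pm\delta_{\{k\}}$ has seminorm at most $4C$. Averaging over the signs gives
$$\sum_{k=p+1}^{p+m}\Big\langle\big|\delta_{\{k\}}-\langle\delta_{\{k\}}\rangle_T\big|^2\Big\rangle_T\le16C^2$$
for every interval $T$ and every $m$. But $\delta_{\{k\}}(x)\equiv-\ell_kx\pmod 1$. So, as $|T|\to\infty$, each term has lower limit at least $\int_0^1\dist(t,\Z)^2\,dt=1/12$. For large $m$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply the implication (a)$\Rightarrow$(c) of Theorem~\ref{thm:scalar} with $\Gamma=\Lambda$ to split $\Lambda$ into Riesz spectra for $I_1,\dots,I_n$. Then apply Theorem~\ref{thm:countable}(a) to each of them, using the lengths of those $T_k$ that lie in $I_j$.
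\end{proof}

\section{Consequences for sampling theory}\label{sec:sampling}

A separated set $\Lambda$ is a set of interpolation for $PW(S)$ exactly when $\E(\Lambda)$ is a Riesz sequence in $L^2(S)$. It is a set of stable sampling exactly when $\E(\Lambda)$ is a frame. Theorem~\ref{thm:onesided} therefore describes both classes for signals with finitely many bands. Theorem~\ref{thm:main} describes the sets that belong to both, and the generating matrix gives the reconstruction.

\begin{corollary}
Let $\Lambda$ and $G$ be as in Theorem~\ref{thm:main}, and let $\xi_\lambda$ be given by \eqref{eqn:xi}. The components $f_j\in PW(I_j)$ of each $f\in PW(S)$ are recovered from the samples of $f$ by
$$\big(f_1(z),\dots,f_n(z)\big)^T=G(z)\sum_{\lambda\in\Lambda}f(\lambda)\,\frac{\xi_\lambda}{z-\lambda}.$$
The series, multiplied termwise by $G$, converges unconditionally in $L^2(\R,\C^n)$.
\end{corollary}

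\begin{proof}
The isomorphism $R\colon\cP\to\ell^2(\Lambda)$ maps the functions $G\xi_\lambda/(z-\lambda)$ to the standard basis.
\end{proof}

Condition \eqref{eqn:A2} holds automatically if $G$ and $1/\det G$ are bounded on $L$. We close with an example in which this makes Theorem~\ref{thm:main} easy to apply.

\begin{corollary}
Let $S=[-\ell_1,0]\cup[g,g+\ell_2]$ with $0<g\le\min(\ell_1,\ell_2-\ell_1)$, and let $0<r<1$. Then the solutions of
$$\cos\pi(\ell_2+\ell_1)\lambda+r\cos\pi(\ell_2-\ell_1)\lambda=0$$
form a Riesz spectrum for $S$.
\end{corollary}

\begin{proof}
Put $u=e^{2\pi i\ell_1z}$, $v=e^{2\pi i\ell_2z}$ and $s=e^{2\pi igz}$. The set $\Lambda$ of solutions is the zero set of
$$\Phi=u^{-1}+r+rvu^{-1}+v=u^{-1}(1+ru)(1+\theta),\qquad\theta=v\,\frac{u+r}{1+ru}.$$
Since $|\theta|<1$ in the upper half-plane, and $\Lambda$ is symmetric under conjugation, $\Lambda$ is real. On $\R$, the argument of $\theta$ is $2\pi(\ell_1+\ell_2)x+O(1)$, and its derivative lies between two positive constants. So the zeros are simple and separated, and they have density $|S|$. The matrix
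$$G=\begin{pmatrix}u^{-1}+r&su^{-1}\\ rvu^{-1}+v&s(r+rvu^{-1}+v)\end{pmatrix}$$
has the frequencies of its first row in $[-\ell_1,0]$ and those of its second row in $[g,g+\ell_2]$. Since $e^{2\pi itz}\in PW(I)+z\,PW(I)$ for $t\in I$, it satisfies Definition~\ref{def:gen}(i). Its column sums are $\Phi$ and $s\Phi$, and $\det G=rs\Phi$. So $G$ is a generating matrix, and both $G$ and $1/\det G$ are bounded on $L$.
\end{proof}

\section{Appendix}

\subsection{Proof of \eqref{eqn:avd}}

Either side of \eqref{eqn:avd} implies that both sets have positive density, and hence bounded gaps. Increasing enumerations by $\Z$ correspond to counting functions through $n_\Gamma(\gamma_k)=k=n_\Lambda(\lambda_k)$, and
$$n_\Gamma-n_\Lambda=\sum_{k\in\Z}\big(\chi_{[\gamma_k,\infty)}-\chi_{[\lambda_k,\infty)}\big).$$
Because the gaps are bounded above and below, this function is bounded if and only if $\lambda_k-\gamma_k$ is bounded. In that case the $k$th term is supported within a fixed distance of $\gamma_k$ and has integral $\lambda_k-\gamma_k$. Consequently
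$$\int_T(n_\Gamma-n_\Lambda)\,dx=\sum_{k:\ \gamma_k\in T}(\lambda_k-\gamma_k)+O(1)$$
uniformly over all bounded intervals $T$, which proves \eqref{eqn:avd}. \hfill$\Box$

\end{document}
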